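\documentclass{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\cut}{\mathrm{cut}}

\title{Min-cuts and Shortest Cycles in Minor-Free Graphs in Deterministic Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We give deterministic linear time algorithms that find a shortest cycle and a minimum cut in a weighted undirected graph excluding a fixed minor.
Even for planar graphs, the best deterministic bound was $O(n\log\log n)$, due to Łącki and Sankowski in ESA'11, and linear time was available only with a constant probability of error.
The gain comes from replacing each piece of the graph by a minor whose size is linear in its boundary, which also lets us maintain both values exactly in a dynamic plane graph in $2^{O(\sqrt{\log n})}$ amortized time.
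\end{abstract}

\section{Introduction}
This paper concerns two problems on undirected graphs with nonnegative real edge weights.
A {\it shortest cycle} is a cycle of least total weight, and a {\it minimum cut} is a lightest set of edges whose removal disconnects the graph.
In planar graphs duality turns either problem into the other.
We work with all graphs that exclude a fixed minor, where there is no such duality, so we treat cycles first and cuts afterwards.

For general graphs, Karger~\cite{karger} gave a randomized near-linear time minimum cut algorithm, and Henzinger {\it et al.}~\cite{hlrw} gave a deterministic one that runs in $\tilde O(m)$ time.
A recent preprint of Gholami {\it et al.}~\cite{gholami} announces an $O(m+n)$ time algorithm.\footnote{Another version of that preprint states the bound $O((m+n)2^{O(\log^* n)})$.}
For weighted graphs it is a Monte Carlo algorithm with success probability $2/3$; their deterministic bound is for unweighted graphs.
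A shortest cycle can be found in $\tilde O(mn)$ time by running Dijkstra's algorithm from every vertex.

In unweighted planar graphs, Chang and Lu~\cite{chang-lu} find a shortest cycle in linear time.
With weights, Chalermsook {\it et al.}~\cite{cfn} solved both problems in $O(n\log^2 n)$ time.
Italiano {\it et al.}~\cite{insw} lowered this to $O(n\log n\log\log n)$, and Łącki and Sankowski~\cite{ls} to $O(n\log\log n)$.
The last bound was later extended to directed planar graphs~\cite{mnnw} and to minimum cuts in graphs of bounded genus~\cite{cefn}, but to our knowledge no deterministic algorithm has improved on it.
For weighted shortest cycles in minor-free graphs we know of nothing faster than the $\tilde O(n^{3/2})$ time that follows from separators.

Here we solve both problems deterministically in $O(n)$ time, which is optimal, for planar graphs and for every other proper minor-closed class.
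In a simple graph with no $K_h$ minor we find a shortest cycle in $h^{O(1)}n$ time (Theorem~\ref{thm:cycle}) and a minimum cut in $O_h(n)$ time (Theorem~\ref{thm:cut}).
The algorithms need no embedding, and they only add and compare weights.
The hidden constants are very large and we have not tried to reduce them.

The method also works under edge insertions and deletions.
We maintain the exact weight of a shortest cycle in a minor-free graph, and of a minimum cut in a plane graph, in deterministic $2^{O(\sqrt{\log n})}$ amortized time per update (Theorem~\ref{thm:dynamic} and Corollary~\ref{cor:dynamic}).
The best earlier exact bound that we know for weighted plane graphs is $\tilde O(n^{5/6})$ in the worst case~\cite{ls}.
Related $(1+\varepsilon)$-approximate structures are known for directed cycles~\cite{karczmarz} and for $st$-cuts~\cite{fgmpp}.
By contrast, exact distances in dynamic planar graphs need $n^{1/2-o(1)}$ time per operation under the APSP conjecture~\cite{abboud}.

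Section~\ref{sec:prelim} collects our tools, and Section~\ref{sec:ls} recalls the algorithm of~\cite{ls} and explains where we depart from it.
Shortest cycles are handled in Section~\ref{sec:cycle}, minimum cuts in Section~\ref{sec:cut} and updates in Section~\ref{sec:dynamic}.
Two auxiliary proofs that use known techniques are in the appendix.

\section{Preliminaries}
\label{sec:prelim}
We write $w(\cdot)$ for the total weight of a set of edges or of a subgraph.
The {\it girth} $g(G)$ is the weight of a shortest cycle of $G$.
For $A\subseteq V(G)$, let $\cut_G(A)$ be the set of edges with exactly one end in $A$, and let $\lambda(G)$ be the minimum of $w(\cut_G(A))$ over $\emptyset\ne A\ne V(G)$.
A minimum over the empty set is $\infty$.
By $\mu(G)$ we denote the number of edges outside a spanning forest of $G$.

\paragraph{Simplifying Assumptions}
Parallel edges are allowed, and two of them form a cycle.
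We assume that there are no loops, since a loop lies in no cut and in no cycle other than itself.
When looking for cycles we discard isolated vertices.
When looking for cuts we assume that the weights are positive and the graph is connected: we delete the edges of weight zero, and if what remains is disconnected, the answer is zero.

\paragraph{Sparse Graphs}
Let $\delta$ be a positive integer, known to the algorithm.
A graph is {\it $\delta$-sparse} if each of its simple minors $H$ satisfies $|E(H)|\le\delta|V(H)|$.
Minors of $\delta$-sparse graphs are $\delta$-sparse.
Planar graphs are $3$-sparse, and graphs with no $K_h$ minor are $O(h\sqrt{\log h})$-sparse~\cite{kostochka,thomason}.
The next lemma is a variant of a standard count of neighborhoods (see, e.g.,~\cite{gajarsky}) and is proved in Appendix~\ref{app:wide}.

\begin{lemma}
\label{lem:wide}
Let $\Gamma$ be a simple $\delta$-sparse graph and let $S\subseteq V(\Gamma)$.
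Call a vertex outside $S$ \emph{wide} if it has more than $2\delta$ neighbors in $S$, and \emph{narrow} if it has between $1$ and $2\delta$.
\begin{enumerate}
\item[(a)] There are at most $|S|$ wide vertices, and at most $2\delta|S|$ edges join them to $S$.
\item[(b)] In $\delta^{O(1)}|V(\Gamma)|$ time one can find $|S|$ subsets of $S$, each of size at most $5\delta^3$, and assign every narrow vertex to a subset that contains all its neighbors in $S$.
\end{enumerate}
\end{lemma}

\paragraph{Graph Division}
A {\it division} of $G$ is a partition of its edges into subgraphs called {\it pieces}.
The {\it boundary} $\partial P$ of a piece $P$ consists of its vertices that also lie in another piece.
We need small pieces with a small total boundary.
Appendix~\ref{app:division} constructs them by the clustering method of Czygrinow {\it et al.}~\cite{chw} and Levi and Ron~\cite{levi-ron}.

\begin{theorem}
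\label{thm:division}
Given a $\delta$-sparse graph with $m$ edges and no isolated vertices, and $0<\eta\le 1/2$, one can find in $(\delta/\eta)^{O(1)}m$ deterministic time a division in which every piece has $(\delta/\eta)^{O(1)}$ edges and $\sum_P|\partial P|\le\eta m$.
\end{theorem}

\paragraph{Breaking Ties}
The {\it cost} of the $j$-th edge $e$ of a piece is the pair $(w(e),2^j)$.
Costs are added coordinatewise and compared lexicographically.
They are positive, and distinct edge sets of one piece have distinct costs.
The word {\it cheapest} always refers to costs; a cheapest object also has minimum weight.

\paragraph{Splitting a Forest}
Both of our size bounds use the following folklore fact.

\begin{lemma}
\label{lem:tokens}
Suppose that $T$ tokens lie on the vertices of a forest $F$, and let $D\ge1$.
There is a set $R$ of at most $T/D$ vertices such that each component of $F-R$ holds fewer than $D$ tokens.
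\end{lemma}
\begin{proof}
Root the trees.
As long as some subtree holds at least $D$ tokens, take a minimal such subtree, put its root in $R$ and discard the subtree.\qed
\end{proof}

\section{Łącki and Sankowski Algorithm}
\label{sec:ls}
The algorithm of~\cite{ls} divides a planar graph into pieces of size $r$ and computes all distances between the boundary vertices of each piece, in $O(n\log r)$ time.
It then runs the recursion of~\cite{cfn} on these distance tables in $O((n/\sqrt r)\log^4 n)$ time.
The second term forces $r$ to be polylogarithmic, and the first term is then $O(n\log\log n)$.

We would rather take pieces of constant size, replace each by a smaller minor and repeat, in the spirit of separator based sparsification~\cite{egis}.
The obstacle is that a minor preserving the distances between $k$ vertices may need $\Omega(k^2)$ vertices, even in a planar graph~\cite{knz}.
As a piece of size $r$ can have $\Theta(\sqrt r)$ boundary vertices, this saves nothing.

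However, once a shortest cycle inside a piece has been recorded, no path of the piece that weighs as much as this cycle can lead to a better answer.
We prove that all the remaining distances are preserved by a minor of size $O(k)$, whatever the weights are.
This bound (Theorem~\ref{thm:threads}) and its counterpart for cuts (Theorem~\ref{thm:cutsize}) are the new ingredients of the paper.

\section{A Linear Time Algorithm for Shortest Cycles}
\label{sec:cycle}
The procedure is shown as Algorithm~\ref{alg:cycle}.
It makes a single recursive call, on a minor with at most half as many edges.
Below, $c=O(\delta^5)$ is the positive integer from Theorem~\ref{thm:threads}.

\begin{algorithm}[t]
\begin{algorithmic}[1]
\Procedure{ShortestCycle}{$\delta$-sparse graph $G$}
\State if $G$ has no edges, report that there is no cycle
\State \textsc{Divide:} apply Theorem~\ref{thm:division} with $\eta=1/(2c)$
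\State \textsc{Conquer:} find a shortest cycle of each piece
\State \textsc{Reduce:} replace each piece $P$ by $\widehat P$ and recurse on the union $\widehat G$
\State return the lightest cycle found
\EndProcedure
\end{algorithmic}
\caption{Finding a shortest cycle by repeated halving}
\label{alg:cycle}
\end{algorithm}

\subsection{Dividing and Conquering Steps}
For $\eta=1/(2c)$ the division takes $\delta^{O(1)}m$ time and its pieces have $\delta^{O(1)}$ edges.
We can therefore run any polynomial time algorithm on all pieces in $\delta^{O(1)}m$ total time.
In particular, we find a shortest cycle of $P$ by computing, for each edge $e$, a shortest path between its ends in $P-e$.

\subsection{Reducing Step}
Consider a piece $P$ and a set $X$ of {\it terminals} with $\partial P\subseteq X\subseteq V(P)$.
Algorithm~\ref{alg:cycle} uses $X=\partial P$; larger sets are needed in Section~\ref{sec:dynamic}.
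A path in $P$ is {\it $X$-geodesic} if it has no interior vertex in $X$ and is the cheapest such path between its ends.
Two vertices are joined by at most one $X$-geodesic path.
An {\it $X$-link} is an $X$-geodesic path between two distinct vertices of $X$.

\begin{lemma}
\label{lem:subpath}
Let $X\subseteq Y$.
If a subpath of an $X$-geodesic path has no interior vertex in $Y$, then it is $Y$-geodesic.
\end{lemma}
\begin{proof}
Otherwise we replace the subpath by a cheaper one whose interior avoids $Y$.
This gives a cheaper walk whose interior avoids $X$, and the walk contains a path with the same ends.\qed
\end{proof}

An $X$-link is {\it useful} if its weight is less than $g(P-X)$.
Let $U$ be the union of the useful links.
Every nonterminal vertex of $U$ has degree at least $2$ in $U$.
The {\it nodes} are the terminals and the vertices of degree at least $3$ in $U$.
Cutting the useful links at the nodes partitions the edges of $U$ into paths, which we call {\it threads}.
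The reduced piece $\widehat P$ has one edge for each thread, with the same ends and weight.
It is computed in polynomial time by Dijkstra's algorithm.
Apart from the weight threshold and the avoidance of terminals, this is the construction of Krauthgamer {\it et al.}~\cite{knz}.

Let $\widehat G$ be the union of the reduced pieces.
A subdivision of $\widehat G$ is a subgraph of $G$, so $\widehat G$ is $\delta$-sparse.

\begin{lemma}
\label{lem:girth}
$g(G)=\min\{g(\widehat G),\ \min_P g(P)\}$.
\end{lemma}
\begin{proof}
Every cycle of $\widehat G$ or of a piece gives a cycle of $G$ of the same weight.
It remains to show that $g(\widehat G)\le g(G)$ when $g(G)<g(P)$ for all $P$.
Let $C$ be a cheapest cycle of $G$.
It lies in no single piece, so it passes through at least two terminals, and the terminals cut it into paths that each lie in one piece.
Let $Q$ be such a path, in a piece $P$ with terminals $X$, and let $Q'$ be the $X$-link with the same ends.

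Suppose that $Q'\ne Q$.
The symmetric difference of $E(C)\setminus E(Q)$ and $E(Q')$ is cheaper than $C$ and has all degrees even.
It is nonempty, because $C$ has an edge outside $P$.
Hence it contains a cycle cheaper than $C$, a contradiction.
So $Q$ is a link, and it is useful since $w(Q)\le w(C)<g(P)\le g(P-X)$.
Thus $C$ is a union of threads.\qed
\end{proof}

\subsection{Size of a Reduced Piece}
We need two lemmas.
The first says that a sparse graph has few independent cycles unless its weight is much larger than its girth.

\begin{lemma}
\label{lem:mu}
If $H$ is $\delta$-sparse and $g(H)\ge g$, where $0<g<\infty$, then $\mu(H)\le 9\delta\,w(H)/g$.
\end{lemma}
\begin{proof}
We may assume that $H$ is connected and has a cycle, so $w(H)\ge g$.
Take a rooted spanning tree $T$ and process its vertices from the leaves up.
Let $h(v)$ be the largest weight of a downward path from $v$ along undeleted edges.
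Delete the edge $e$ from $v$ to its parent if $h(v)+w(e)\ge g/8$.
Then $h(v)<g/8$ for all $v$, so all paths in the resulting forest weigh less than $g/4$.
Each deleted edge, together with the component just below it, weighs at least $g/8$.
Hence there are at most $1+8w(T)/g$ components.

Consider the edges outside $T$ that weigh less than $g/4$.
None has both ends in one component, and no two join the same pair of components, since either would give a cycle lighter than $g$.
Contracting the components shows that there are at most $\delta(1+8w(T)/g)$ such edges.
At most $4(w(H)-w(T))/g$ other edges lie outside $T$.
The total is at most $\delta+8\delta\,w(H)/g\le 9\delta\,w(H)/g$.\qed
\end{proof}

An edge is {\it private} to a member of a family of paths or cuts if it belongs to that member and to no other.
Two paths {\it conflict} if they have four distinct ends and share a vertex.
The second lemma adapts the sampling proof of the crossing number inequality (see~\cite{book}).

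\begin{lemma}
\label{lem:crossing}
In a $\delta$-sparse piece, consider a family of $p$ $Y$-links, each with a private edge, and let $I$ be the number of conflicting pairs.
Then $q^2p-q^4I\le\delta q|Y|$ for every $0<q\le1$.
\end{lemma}
\begin{proof}
Sample each vertex of $Y$ independently with probability $q$, and keep the links with both ends sampled.
Then drop one link from each conflicting pair that was kept.
In expectation at least $q^2p-q^4I$ links remain.
It suffices to show that their number never exceeds $\delta$ times the number of sampled vertices.

Fix one private edge in each link.
Its removal splits the link into two halves, one at each end.
For a sampled vertex $s$, let $B_s$ consist of $s$ and the halves at $s$ of the remaining links.
This is a connected subgraph whose only vertex in $Y$ is $s$.
We claim that these subgraphs are disjoint.
Suppose that $v$ lies in the half of $Q$ at $s$ and in the half of $Q'$ at $s'\ne s$.
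Then $Q\ne Q'$, and as they do not conflict, they have a common end $u$.
By Lemma~\ref{lem:subpath} their subpaths from $u$ to $v$ are both $Y$-geodesic, so they coincide and contain no private edge.
Thus $v$ lies in the halves of $Q$ and $Q'$ at $u$, and $s=u=s'$, a contradiction.

Contract each $B_s$ to $s$.
Distinct links have distinct pairs of ends, so the fixed private edges of the remaining links form a simple minor on the sampled vertices.\qed
\end{proof}

To apply Lemma~\ref{lem:crossing} we need few conflicts.
We obtain this by adding a small number of terminals, for the analysis only, and trimming the links at them.

\begin{theorem}
\label{thm:threads}
There is an integer $c=O(\delta^5)$ such that every $\delta$-sparse piece with $k$ terminals has at most $ck$ threads.
\end{theorem}
\begin{proof}
Let $g=g(P-X)$.
If $g=0$, no link is useful, so let $g>0$.
Choose an inclusion-minimal family $\mathcal Q$ of useful links whose union is $U$, and let $p=|\mathcal Q|$.
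Every $Q\in\mathcal Q$ has a private edge $e_Q$.
We first bound $p$ and then the number of threads.

\smallskip\noindent{\it A forest that the links rarely leave.}
The {\it load} of an edge is the number of members of $\mathcal Q$ containing it.
Let $H=U-X$, and let $H_j$ be the spanning subgraph of $H$ formed by the edges of load at least $j$.
Build a spanning forest $F$ of $H$ greedily, in order of nonincreasing load.
It contains a spanning forest of every $H_j$, so exactly $\mu(H_j)$ edges of $H_j$ lie outside $F$.
For finite $g$, Lemma~\ref{lem:mu} bounds the total load of $E(H)\setminus E(F)$ by
\[
\sum_{j\ge1}\mu(H_j)\le\frac{9\delta}{g}\sum_{j\ge1}w(H_j)\le\frac{9\delta}{g}\sum_{Q\in\mathcal Q}w(Q)\le 9\delta p .
\]
For $g=\infty$ the graph $H$ is a forest and this load is $0$.
In both cases we also have $\mu(H)\le9\delta p$.

\smallskip\noindent{\it Trimming the links.}
The {\it marked edges} of $Q$ are $e_Q$ and the edges of $Q$ in $E(H)\setminus E(F)$.
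Put a token of $Q$ on each nonterminal end of each of its marked edges.
There are at most $2(p+9\delta p)\le\beta p$ tokens, where $\beta=20\delta$.
Apply Lemma~\ref{lem:tokens} to $F$ with $D=16\delta^2\beta^3$ and set $Y=X\cup R$, so that $|Y|\le k+\beta p/D$.
Cut each $Q$ at the vertices of $Y$, and let $Q^-$ be the part containing $e_Q$.
By Lemma~\ref{lem:subpath}, the paths $Q^-$ are $p$ $Y$-links, and each has a private edge.

Let $v$ be an interior vertex of $Q^-$.
Walk from $v$ along $Q^-$ towards $e_Q$, and stop at the first vertex, possibly $v$ itself, that is an end of a marked edge of $Q$.
The walk visits only interior vertices of $Q^-$ and uses only unmarked edges, so it stays in $F-R$.
Hence the component of $F-R$ containing $v$ holds a token of $Q$.
A common vertex of two conflicting $Y$-links is interior to both.
So whenever two trimmed links conflict, some component holds a token of each.
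Every component holds fewer than $D$ tokens, which gives $I\le\beta pD/2$.

Now use Lemma~\ref{lem:crossing} with $q=1/(4\delta\beta^2)$.
Since $q^2\beta D=1$, we have $q^4I\le q^2p/2$, and therefore
\[
p\le\frac{2\delta|Y|}{q}\le 8\delta^2\beta^2\Bigl(k+\frac{\beta p}{D}\Bigr)=8\delta^2\beta^2k+\frac p2 .
\]
Thus $p\le16\delta^2\beta^2k=O(\delta^4k)$.

\smallskip\noindent{\it Counting the threads.}
Let $\theta$ be the number of threads and $b$ the number of nonterminal nodes.
Split every terminal of $U$ into leaves, one for each incident edge.
This creates $\ell\le2p$ leaves, and the cycles of the resulting graph are those of $H$.
Hence $\theta\le\mu(H)+\ell+b$, while counting degrees gives $2\theta\ge\ell+3b$.
Eliminating $b$, we get $\theta\le3\mu(H)+2\ell\le31\delta p=O(\delta^5k)$.\qed
\end{proof}

\subsection{Terminal Step}
By Theorem~\ref{thm:threads}, the graph $\widehat G$ has at most $c\sum_P|\partial P|\le m/2$ edges.
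The recursion stops when no edge is left, and it is correct by Lemma~\ref{lem:girth}.
Each edge of $\widehat G$ stores its thread, so a cycle returned by the recursive call is turned into a cycle of $G$ in $O(m)$ time.
The running time satisfies $T(m)\le T(\lfloor m/2\rfloor)+\delta^{O(1)}m$, which proves our first result.

\begin{theorem}
\label{thm:cycle}
A shortest cycle of a $\delta$-sparse graph with nonnegative real weights can be found deterministically in $\delta^{O(1)}(n+m)$ time.
\end{theorem}

A planar graph can be embedded in linear time~\cite{ht}, and the minimal cuts of a connected plane graph are the cycles of its dual.
So Theorem~\ref{thm:cycle} already settles both problems in the planar case.

\begin{corollary}
A shortest cycle and a minimum cut of a simple weighted planar graph can be found deterministically in $O(n)$ time.
\end{corollary}

\section{A Linear Time Algorithm for Min-cuts}
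\label{sec:cut}
To find minimum cuts without duality we follow the steps of Section~\ref{sec:cycle}, but we contract the unneeded edges instead of deleting them.
In this section $\delta$ is fixed.
The dividing step uses $\eta=1/(2c')$, where $c'$ is the constant of Theorem~\ref{thm:cutsize}.
The pieces then have constant size, and everything inside a piece is computed by exhaustive search.

\subsection{Conquering and Reducing Steps}
Assume that there are at least two pieces, and consider a piece $P$ with terminals $X=\partial P$.
As $G$ is connected, every component of $P$ contains a terminal.
The conquering step computes
\[
\lambda_P=\min\{w(\cut_P(A)) : \emptyset\ne A\subseteq V(P)\setminus X\}>0 .
\]
For each $B\subseteq X$, choose a set $A_B\subseteq V(P)$ with $A_B\cap X=B$ whose cut in $P$ is cheapest.
We call $\cut_P(A_B)$ {\it useful} if its weight is less than $\lambda_P$, and we now let $U$ be the union of the useful cuts.
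Take a maximal forest in $P-U$ in which no tree contains two terminals.
The reduced piece $\widetilde P$ is obtained by contracting this forest, deleting loops and merging parallel edges by adding their weights.
This is a thresholded form of the mimicking networks of Hagerup {\it et al.}~\cite{hagerup}.
Chalermsook {\it et al.}~\cite{cdk} obtained networks of linear size for cuts with a bounded number of edges, whereas a useful cut may have any number of edges.

The union $\widetilde G$ of the reduced pieces is a contraction of $G$, up to merged parallel edges.
It is therefore connected and $\delta$-sparse.

\begin{lemma}
\label{lem:cut}
$\lambda(G)=\min\{\lambda(\widetilde G),\ \min_P\lambda_P\}$.
\end{lemma}
\begin{proof}
Each finite term on the right is the weight of a cut of $G$.
Suppose that $\lambda(G)<\lambda_P$ for all $P$, and let $\cut_G(A)$ be a minimum cut.
If $A$ had no boundary vertex, any piece $P$ meeting $A$ would contribute at least $\lambda_P$ to the cut.
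So $A$ contains a boundary vertex, and so does its complement.
In every piece replace $A\cap V(P)$ by $A_B$, where $B=A\cap\partial P$.
No boundary vertex changes sides and the weight does not grow, so we still have a minimum cut.
Its part in each piece is useful, and hence it contains no contracted edge.\qed
\end{proof}

\subsection{Size of a Reduced Piece}
We again start from a forest that fits the useful objects well.
As in Karger's algorithm~\cite{karger}, a typical cut will contain only a few of its edges.
The sampling argument is replaced by a count of local patterns.

\begin{theorem}
\label{thm:cutsize}
There is a positive integer $c'$, depending only on $\delta$, such that $\widetilde P$ has at most $c'k$ edges, where $k=|X|$.
\end{theorem}
\begin{proof}
If $V(P)=X$, there are at most $\delta k$ edges, so assume that $\lambda_P<\infty$.
Call a connected subgraph {\it free} if it has no terminal.
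For every edge set $E'$,
\begin{equation}
\label{eq:free}
P-E'\text{ has at most }2w(E')/\lambda_P\text{ free components,}
\end{equation}
because the cut around each of them lies in $E'$ and weighs at least $\lambda_P$.
Choose an inclusion-minimal family $\mathcal Z$ of useful cuts whose union is $U$, and let $p=|\mathcal Z|$.
Every $Z\in\mathcal Z$ has a private edge $e_Z$.
The vertices of $\widetilde P$ correspond to the terminals and the free components of $P-U$.
Since $w(U)\le p\lambda_P$, the simple graph $\widetilde P$ has at most $k+2p$ vertices and $\delta(k+2p)$ edges.
So it suffices to prove that $p\le2Dk$, where
\[
a=18\bigl(2+2^{5\delta^3}\bigr),\quad \Delta=16\delta a,\quad \sigma=(\Delta+1)^{46}\,2^{96\delta\Delta},\quad D=4a(\delta+\sigma).
\]

\smallskip\noindent{\it A forest that the cuts rarely cross.}
The load of an edge is now the number of members of $\mathcal Z$ containing it.
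Let $U_j$ be the set of edges of load at least $j$.
Build a forest $F$ on $V(P)$ by scanning the edges in order of nondecreasing load, adding each edge that neither closes a cycle nor puts two terminals in one tree.
After the edges of load less than $j$ have been scanned, the free trees span exactly the free components of $P-U_j$.
Each edge added later lowers the number of free trees by one, and none is left at the end.
By~(\ref{eq:free}),
\[
\sum_{Z\in\mathcal Z}|Z\cap E(F)|=\sum_{j\ge1}|U_j\cap E(F)|\le\frac{2}{\lambda_P}\sum_{j\ge1}w(U_j)=\frac{2}{\lambda_P}\sum_{Z\in\mathcal Z}w(Z)\le2p .
\]
Put a token of $Z$ on both ends of $e_Z$ and of every edge of $Z\cap E(F)$.
There are at most $6p$ tokens.
Apply Lemma~\ref{lem:tokens} and set $Y=X\cup R$, so that $|Y|\le k+6p/D$.
Root each tree of $F$ at its terminal.
The {\it owner} of a vertex outside $Y$ is its nearest ancestor in $Y$.
All vertices in a component of $F-Y$ have the same owner, which is adjacent to that component.

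\smallskip\noindent{\it Forming clusters.}
We partition $V(P)\setminus Y$ into {\it clusters}, starting from the components of $F-Y$.
Let $\Gamma$ be the simple graph obtained from $P$ by identifying the vertices of each cluster.
The owners of a cluster are the owners of its vertices, and they are among its neighbors in $\Gamma$.
A cluster is {\it small} if it has fewer than $D$ tokens and at most $2\delta$ owners.
Initially all clusters are small and $\Gamma$ is a minor of $P$.
As long as two small clusters are adjacent in $\Gamma$ or have the same neighbors in $\Gamma$, we merge them.
The effect on $\Gamma$ is that of contracting an edge or deleting a vertex, so $\Gamma$ stays $\delta$-sparse.

At the end every cluster has fewer than $2D$ tokens and at most $4\delta$ owners.
At most $6p/D$ clusters have $D$ or more tokens, and by Lemma~\ref{lem:wide}(a) at most $|Y|$ have more than $2\delta$ owners.
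So the set $S$ formed by $Y$ and the clusters that are not small has size at most $2|Y|+6p/D\le18(k+p/D)$.
The small clusters have distinct nonempty neighborhoods, all contained in $S$.
By both parts of Lemma~\ref{lem:wide} there are at most $(1+2^{5\delta^3})|S|$ of them.
Hence
\[
N:=|V(\Gamma)|\le a(k+p/D).
\]

\smallskip\noindent{\it Counting the cuts.}
We set aside three kinds of cuts $Z\in\mathcal Z$.
\begin{enumerate}
\item Cuts with more than $24$ tokens. There are at most $p/4$ of them.
\item Cuts with a token in a cluster of degree above $\Delta$ in $\Gamma$. There are at most $2\delta N/\Delta$ such clusters, and so at most $4\delta DN/\Delta$ such cuts.
\item Cuts for which both ends of $e_Z$ are in $Y$. Parallel edges lie in the same cuts, so these private edges give distinct edges of $\Gamma$. There are at most $\delta N$ such cuts.
\end{enumerate}
Let $Z$ be any other member of $\mathcal Z$, and fix $B$ with $Z=\cut_P(A_B)$.
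The {\it side} of a vertex tells whether it is in $A_B$.
Call a cluster {\it touched} if it holds a token of $Z$.
A vertex of an untouched cluster is on the side of its owner: each edge of the path of $F$ between them has an end in the cluster, and so is not in $Z$.

In the subgraph of $\Gamma$ induced by the touched clusters, take the component that contains an end of $e_Z$.
Call it the {\it core} of $Z$, and let $W$ be the union of its clusters.
Every neighbor of the core in $\Gamma$ is a vertex of $Y$ or an untouched cluster.
The {\it signature} of $Z$ consists of the core, the sides of its neighbors in $Y$, and the sides of the owners of its neighboring clusters.

The signature determines the side of every vertex outside $W$ that has a neighbor in $W$.
As $W$ contains no terminal, $A_B$ places the vertices of $W$ so that, given these sides, the set of cut edges with an end in $W$ is cheapest.
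This edge set is unique, so it too is determined by the signature.
It contains the private edge $e_Z$.
Consequently distinct cuts have distinct signatures.

A core is a connected set of at most $24$ clusters of degree at most $\Delta$.
It is the vertex set of a walk with at most $46$ steps, so there are at most $N(\Delta+1)^{46}$ cores.
A core has at most $24\Delta$ neighbors, and each accounts for at most $4\delta$ recorded sides.
Thus there are at most $\sigma N$ signatures.
Altogether,
\[
p\le\frac p4+\frac{4\delta DN}{\Delta}+(\delta+\sigma)N=\frac p4+\frac{DN}{2a}\le\frac{3p}{4}+\frac{Dk}{2},
\]
and $p\le2Dk$ follows.\qed
\end{proof}

\subsection{Terminal Step}
If the division has a single piece, then $G$ has constant size and we try all cuts.
Otherwise we recurse on $\widetilde G$, which has at most $c'\eta m=m/2$ edges, undo the contractions in the returned cut, and compare it with the cuts found in the conquering step.
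This is correct by Lemma~\ref{lem:cut}, and the times of the calls form a geometric series.

\begin{theorem}
\label{thm:cut}
For every fixed $\delta$, a minimum cut of a $\delta$-sparse graph with nonnegative real weights can be found deterministically in $O(n+m)$ time.
\end{theorem}

\section{Dynamic Shortest Cycle}
\label{sec:dynamic}
We now fix $\delta$ and maintain $g(G)$ under insertions and deletions of weighted edges, assuming only that $G$ stays $\delta$-sparse.
We keep all graphs of the recursion and rebuild each of them periodically.
Such hierarchies of vertex sparsifiers are a known tool; see Chen {\it et al.}~\cite{cghps}.
What we have to show is that our reduced pieces change slowly.

\subsection{Changes within a Piece}
A piece will undergo two operations: {\it promoting} a vertex to a terminal, and {\it removing} an edge whose ends are both terminals.
The costs of the other edges stay fixed.

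\begin{lemma}
\label{lem:recourse}
Consider a sequence of operations on a piece that includes $d$ removals and ends with $k$ terminals.
At most $(2c+1)k+d$ threads are created, counting those present at the start.
\end{lemma}
\begin{proof}
A promotion does not decrease $g(P-X)$.
By Lemma~\ref{lem:subpath}, each useful link therefore stays useful or splits into two useful links.
The removal of $e$ does not change $P-X$, and the only link that can contain $e$ is $e$ itself, so all other useful links stay useful.
Hence only removed edges ever leave $U$, and a node always remains a node.

It follows that a thread disappears only if it is a removed edge or one of its interior vertices becomes a node.
A vertex becomes a node at most once, and just before that it is interior to at most one thread.
By Theorem~\ref{thm:threads}, at the end there are at most $ck$ threads, and so at most $k+ck$ nodes.
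Thus at most $d+k+ck$ threads disappear and at most $ck$ survive.\qed
\end{proof}

\subsection{Data Structures and Updates}
Suppose that $G$ starts empty and never has more than $m\ge2$ edges.
Set
\[
\kappa=2^{\lceil\sqrt{\log m}\,\rceil},\qquad L=\lceil\log_\kappa m\rceil,\qquad \eta=\frac1{5c\kappa},\qquad m_i=5c\kappa^{L-i}.
\]
We maintain $\delta$-sparse graphs $G_0=G,G_1,\dots,G_L$, where $G_i$ has at most $m_i$ edges.
For each $i<L$ we keep a division of $G_i$, terminal sets containing the boundaries, and a heap with the girths of the pieces.
The next graph is $G_{i+1}=\widehat{G_i}$.
By Lemma~\ref{lem:girth}, $g(G)$ is the least of the $L$ heap minima and the girth of the constant size graph $G_L$.

The updates of $G_i$ are grouped into {\it phases} of $\eta m_i=\kappa^{L-i-1}$ updates.
A phase begins by computing a new division with Theorem~\ref{thm:division} and taking the boundary vertices as terminals.
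To delete an edge, we promote its ends in its piece and remove it.
To insert an edge, we promote each end that is a nonterminal of some piece (that piece is unique), and make the edge a new piece with two terminals.
In both cases we recompute the girths and threads of the at most three affected pieces.
After each update or rebuilding we pass the changed threads to level $i+1$ as edge updates, with all deletions before the insertions.
Every intermediate graph is then a subgraph of the old or the new $G_{i+1}$.

An update adds at most four terminals, so the terminal sets have total size at most $5\eta m_i$ throughout a phase.
By Theorem~\ref{thm:threads}, $G_{i+1}$ has at most $5c\eta m_i=m_{i+1}$ edges, as required.
By Lemma~\ref{lem:recourse}, a phase creates at most $(5(2c+1)+1)\eta m_i\le16c\eta m_i$ threads.
Each of them causes at most one insertion and one deletion in $G_{i+1}$.

Let $t_i$ be the total number of updates of $G_i$.
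Level $i$ begins at most $1+t_i/(\eta m_i)$ phases, so $t_{i+1}\le32c(t_i+\eta m_i)$.
As $m_{i+1}=5c\eta m_i$ and $\eta\le1/5$, this gives
\[
t_{i+1}+m_{i+1}\le32c\,(t_i+m_i).
\]
A phase takes $\kappa^{O(1)}m_i\log m$ time, where the logarithm pays for heaps and dictionaries.
So level $i$ takes $\kappa^{O(1)}(t_i+m_i)\log m$ time, and all levels together take $\kappa^{O(1)}(32c)^L(t_0+m_0)\log m$.
Since $L=O(\sqrt{\log m})$ and $m_0\le5c\kappa m$, we have proved the following.

\begin{theorem}
\label{thm:dynamic}
Fix $\delta$, and let $G$ be an initially empty graph that is always $\delta$-sparse and has at most $m$ edges.
A deterministic algorithm reports $g(G)$ after each of $t$ edge insertions and deletions in $(t+m)\,2^{O(\sqrt{\log m})}$ total time.
\end{theorem}

\subsection{Min-cuts in Plane Graphs}
Let $G$ be a simple plane graph on $n\ge2$ vertices, in which each insertion specifies the place of the new edge in the embedding.
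We maintain an auxiliary graph $G^\circ$ with one vertex for each of the two sides of every edge of $G$.
The two sides of $e$ are joined by an edge of weight $w(e)$.
The edge sides along each facial walk are joined in order by a path of zero weight, with an arbitrary starting point.
Thus $G^\circ$ arises from the duals of the components of $G$ by expanding each dual vertex into a path that follows its rotation.
It is planar and has $O(n)$ edges.
Contracting a forest of zero weight preserves the girth, if loops count as cycles, so $g(G^\circ)=\lambda(G)$ when $G$ is connected.

An update of $G$ changes the successors of $O(1)$ edge sides in the facial walks.
We repair the paths by $O(1)$ splits and concatenations, which take $O(\log n)$ time with balanced trees.
This causes $O(1)$ edge updates in $G^\circ$, and we again do the deletions first.
Finally, if $G$ has $f$ facial walks and $z$ isolated vertices, then by Euler's formula it has $(n-|E(G)|+f+z)/2$ components.
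So we know when $G$ is disconnected, in which case $\lambda(G)=0$.

\begin{corollary}
\label{cor:dynamic}
After $n\,2^{O(\sqrt{\log n})}$ preprocessing time, the weights of a shortest cycle and of a minimum cut of a simple plane graph can be maintained deterministically in $2^{O(\sqrt{\log n})}$ amortized time per update.
\end{corollary}

\appendix

\section{Proof of Lemma~\ref{lem:wide}}
\label{app:wide}
Suppose that there are $j$ wide vertices, joined to $S$ by $M$ edges.
Then $2\delta j\le M\le\delta(|S|+j)$.
Hence $j\le|S|$ and $M\le2\delta|S|$, which is part~(a).

For part~(b), let $J$ be the simple graph on $S$ in which two vertices are adjacent if they have a common narrow neighbor.
We say that this neighbor {\it covers} the edge.
For $S'\subseteq S$, take a minimal set of narrow vertices that covers all edges of $J[S']$.
Each of its members covers an edge of $J[S']$ that no other member covers.
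Choosing one such edge per member gives a simple minor of $\Gamma$ on $S'$, so there are at most $\delta|S'|$ members.
Each covers at most $2\delta^2$ edges, and thus $J[S']$ has at most $2\delta^3|S'|$ edges.

By repeatedly deleting a vertex of degree at most $4\delta^3$, we order $S$ so that every vertex has at most $4\delta^3$ later neighbors in $J$.
For $x\in S$, let $L_x$ consist of $x$ and its later neighbors.
The neighbors in $S$ of a narrow vertex form a clique of $J$, so they lie in $L_x$, where $x$ is the first of them.
The graph $J$ is built by radix sort, and all steps take $\delta^{O(1)}|V(\Gamma)|$ time.\qed

\section{Proof of Theorem~\ref{thm:division}}
\label{app:division}
We use the separator theorem of Alon, Seymour and Thomas~\cite{ast}: in an $N$-vertex graph with no $K_h$ minor, one can find in polynomial time $O(h^{3/2}\sqrt N)$ vertices whose removal leaves components with at most $2N/3$ vertices.
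A $\delta$-sparse graph has no $K_{2\delta+2}$ minor.
Apply the theorem repeatedly to components with more than $s$ vertices, charging $O(\delta^{3/2}/\sqrt{N'})$ to each vertex of a component of size $N'$ when it is split.
The charges to one vertex grow geometrically.
So we remove $O(\delta^{3/2}N/\sqrt s)$ vertices in total and leave components with at most $s$ vertices.

\paragraph{Clustering}
Let $d=\lceil43\delta^3/\eta\rceil$.
Set aside the vertices of degree above $d$; there are at most $2m/d$ of them.
We keep the other vertices, at most $2m$ in number, partitioned into connected clusters of size at most $s$, where $s$ is a sufficiently large constant multiple of $\delta^5d^4$.
Let $M$ be the number of edges joining different clusters.
We start with singletons, so $M\le m$, and repeat the following round.

Form the simple graph of clusters, in which the multiplicity of an edge is the number of edges of $G$ it represents.
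Every cluster that has an incident edge picks one of largest multiplicity, with ties broken by a fixed order of the edges.
The picked edges form a forest.
Every subgraph of the graph of clusters has a vertex of degree at most $2\delta$, so this graph has an orientation with out-degrees at most $2\delta$.
Hence the multiplicities of the picks add up to at least $M/(2\delta)$.
An edge is picked at most twice, so the forest has total multiplicity at least $M/(4\delta)$.
Root its trees and split the edges by the parity of their depth into two forests of stars.
Take the one with larger total multiplicity and merge each of its stars into one cluster.
This lowers $M$ by at least $M/(8\delta)$.

The center of a star has at most $ds$ neighbors, so a merged cluster has at most $s+ds^2$ vertices.
We break it by separators, as above, into components of size at most $s$, and make each removed vertex a singleton.
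Over all clusters this raises $M$ by $O(d\,\delta^{3/2}m/\sqrt s)$, which is at most $m/(8\delta d)$ by the choice of $s$.
The new value $M'$ therefore satisfies
\[
M'-\frac md\le\Bigl(1-\frac1{8\delta}\Bigr)\Bigl(M-\frac md\Bigr).
\]
A round takes $(\delta d)^{O(1)}m$ time, and after $\lceil8\delta\ln d\rceil$ rounds $M\le2m/d$.
Let $S$ consist of the vertices set aside and one end of every edge joining different clusters.
Then $|S|\le4m/d$, and every component of $G-S$ has at most $ds$ incident edges.

\paragraph{Forming the Pieces}
A {\it fragment} is a component of $G-S$ together with all its incident edges.
There are at most $m$ fragments.
Contract each component of $G-S$, discard parallel edges and apply Lemma~\ref{lem:wide}.
We create pieces of three kinds, all with their boundaries in $S$.
\begin{enumerate}
\item Each wide fragment, and each fragment with no vertex in $S$, is a piece. Their total boundary is at most $2\delta|S|\le8\delta m/d$.
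\item The narrow fragments assigned to one subset of $S$ are packed $d$ to a piece, with at most one piece not full. This gives at most $|S|+m/d$ pieces, each with at most $5\delta^3$ boundary vertices, for a total of at most $25\delta^3m/d$.
\item The edges with both ends in $S$ form at most $\delta|S|$ classes of parallel edges. Each class is packed $d$ edges to a piece, with at most one piece not full. Their total boundary is at most $2(\delta|S|+m/d)\le10\delta m/d$.
\end{enumerate}
Every piece has at most $d^2s=(\delta/\eta)^{O(1)}$ edges, and $\sum_P|\partial P|\le43\delta^3m/d\le\eta m$.\qed

\end{document}
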